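\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\h}{\mathfrak h}
\newcommand{\cC}{\mathcal C}
\newcommand{\vac}{{\bf 1}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Simple vertex algebras with a free field realization]{On simple vertex algebras with a free field realization and their generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a simple self-dual vertex operator algebra of CFT type is strongly finitely generated as soon as it embeds in a vertex algebra freely generated by finitely many even fields of positive weight. Nothing is assumed about the way the subalgebra is defined, so Hilbert's fourteenth problem has a positive answer in this setting. The same conclusion holds for lattice-graded subalgebras of lattice vertex superalgebras of any signature. We then show that such a subalgebra is $C_2$-cofinite whenever the momenta of the exponentials it contains span the Heisenberg space. In particular, for kernels of screening operators whose momenta lie in an open half-space, $C_2$-cofiniteness follows from simplicity and self-duality. The main tool is a Noetherian property of vertex operators acting on vectors with poles of bounded order.
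\end{abstract}

\maketitle

\section{Introduction}

Many irrational vertex algebras are known through an embedding into free fields. For example, Adamovi\'c and Milas \cite{AM} realize $V_{-1}(\mathfrak{sl}(n))$, its parafermion algebra, its vacuum space and its infinite extension $\mathcal U^{(n)}$ inside a product of symplectic fermions and a lattice vertex algebra. Such an embedding gives access to modules and characters. The finiteness properties raised in \cite{AM}, namely $C_2$-cofiniteness and the quasi-lisse property, are harder to see, and both require a finite set of strong generators.

Commutative algebra gives no reason to expect such a set. Nagata's solution of Hilbert's fourteenth problem \cite{Na} shows that even rings of invariants need not be finitely generated. For differential algebras this already fails for $\C[x,\partial x,\dots]^{\Z_2}$. However, de Boer, Feh\'er and Honecker \cite{dBFH} observed in examples that quantum corrections eliminate all but finitely many generators.

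This has been proved in several families. Reductive orbifolds of free field algebras and affine cosets at generic level are treated in \cite{Lin,CL,CL2}, and cosets related to Howe duality in \cite{LS}. For finite groups there are the theorems of Miyamoto \cite{Mi2} and, very recently, Riesen \cite{Ri}. Kernels of screening operators and BRST reductions have been treated family by family, as in \cite{AM2,AFM,ADS,He}. These arguments rely on a group action or on explicit knowledge of the algebra. Our aim is to show that simplicity and self-duality are enough.

We now state the results. We call a vertex operator superalgebra $V$ \emph{self-dual} if it is of CFT type and has a nondegenerate invariant form. Equivalently, $V$ is of CFT type, simple, and $L(1)V_1=0$. We call a vertex algebra \emph{integral} if it has a filtration whose associated graded is a commutative domain that is generically of finite type as a differential algebra (Section \ref{integral}). Examples are Heisenberg and Weyl vertex algebras, half-lattice vertex algebras, chiral differential operators, universal affine and $\mathcal W$-algebras of Lie algebras, and their tensor products.

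\begin{theorem}\label{A}
Let $V$ be self-dual.
\begin{itemize}
\item[(1)] If $V$ embeds in an integral vertex algebra $W$, then $V$ is strongly finitely generated.
\item[(2)] The same holds if $V$ is a full subalgebra of $W\otimes\cC$, where $W$ is integral and $\cC$ is a simple $C_2$-cofinite vertex operator superalgebra of CFT type.
\end{itemize}
\end{theorem}

The embedding need not respect conformal vectors or gradings. \emph{Full} means that $\cC$ can be recovered from $V$ by inverting leading terms that lie in $W$ (Section \ref{full}). Part (2) is designed for realizations of the kind found in \cite{Ad,BMR}. Part (1) applies, for instance, to every unitary subalgebra of a Heisenberg vertex algebra, and to affine cosets at every irrational level (Corollary \ref{cosets}).

Next we consider a lattice vertex superalgebra $V_L=M_\h(1)\otimes\C_\varepsilon[L]$ with a possibly shifted conformal vector. The lattice may have any signature and need not span $\h$. A subalgebra is called \emph{graded} if it is $L$-graded and stable under $L(0)$ and $L(1)$.

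\begin{theorem}\label{B}
Every self-dual graded subalgebra of $V_L$ is strongly finitely generated.
\end{theorem}

\begin{theorem}\label{C}
Let $V$ be a self-dual graded subalgebra of $V_L$. If the set $\{\alpha\in L: e^\alpha\in V\}$ spans $\h$, then $V$ is $C_2$-cofinite.
\end{theorem}

Kernels of short screening operators are expected to be a general source of $C_2$-cofinite logarithmic vertex algebras \cite{FT,AM3,ST,Le}. Theorem \ref{C} reduces this expectation, in every rank, to self-duality (Corollary \ref{screening}). No singular vectors or Zhu algebras have to be computed.

The method has limits. It gives no bound on the weights of the generators. It does not treat arbitrary subalgebras of free fermions, and it does not decide whether a given kernel of screening operators is simple.

\section{Self-dual and integral vertex algebras}

We write $a(z)=\sum a_{(k)}z^{-k-1}$ and $R_V=V/C_2(V)$. We use the standard fact that, for a vertex superalgebra of CFT type, homogeneous lifts of generators of $R_V$ strongly generate $V$ (see \cite{Ar}).

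\subsection{The dual of the $C_2$-algebra}
CFT type means that $V=\bigoplus_{n\in\frac12\Z_{\ge0}}V_n$ with $\dim V_n<\infty$ and $V_0=\C\vac$. Of the conformal structure of $V$ we only use $L(0)$ and $L(\pm1)$, so we allow M\"obius vertex superalgebras. An invariant form satisfies
\begin{equation}\label{adjoint}
(a_{(k)}v,u)=\epsilon\sum_{j\ge0}\frac1{j!}\bigl(v,(L(1)^ja)_{(2n-k-j-2)}u\bigr)\qquad(a\in V_n),
\end{equation}
where the root of unity $\epsilon$ depends on $n$ and on the parities. A nondegenerate one exists if and only if $V$ is simple and $L(1)V_1=0$; see \cite{Li1}, and \cite{BG} for the present generality.

\begin{lemma}\label{dual}
Let $V$ be self-dual and put $S_V=C_2(V)^\perp$. For $a\in V_n$ of definite parity, with $n>0$, put $\tau(a)=a_{(2n-1)}$.
\begin{itemize}
\item[(1)] We have $a_{(k)}S_V=0$ for $k\ge2n$.
\item[(2)] The operator $\tau(a)$ preserves $S_V$. Up to the constant $\epsilon$, it is the transpose of multiplication by $a$ on $R_V$.
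\item[(3)] Suppose that $\tau(a^1),\dots,\tau(a^m)$ have the same common kernel in $S_V$ as all the operators $\tau(a)$. Then $a^1,\dots,a^m$ strongly generate $V$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $v\in S_V$ in (\ref{adjoint}). For $k\ge2n$ all terms on the right vanish. For $k=2n-1$ only $\epsilon(v,a_{(-1)}u)$ remains. This proves (1) and (2). The space $S_V$ is the graded dual of $R_V$. Hence in (3) the $a^i$ generate the ideal of elements of positive weight in $R_V$, and so they generate $R_V$ as an algebra.
\end{proof}

\subsection{Integral vertex algebras}\label{integral}
Let $W$ be a purely even vertex algebra. Consider an increasing filtration $(F_pW)_{p\in\Z}$ with union $W$, intersection zero and $\vac\in F_0W$. We require that for $a\in F_pW$ and $b\in F_qW$
$$a_{(k)}b\in F_{p+q}W\quad(k\in\Z),\qquad a_{(k)}b\in F_{p+q-1}W\quad(k\ge0).$$
Then $\gr W$ is a commutative algebra with a derivation $\partial$ (cf. \cite{Li2}). We say that $W$, with this filtration, is \emph{integral} if $\gr W$ is a domain and there are $\varphi_1,\dots,\varphi_m\in\gr W$ such that its fraction field is algebraic over $\C(\partial^j\varphi_i: 1\le i\le m,\ j\ge0)$.

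If $W$ is freely generated by finitely many even fields of positive half-integral weight, we give each generator, and all its derivatives, a degree equal to twice the weight of the generator. Then $\gr W$ is a differential polynomial ring, so $W$ is integral. Chiral differential operators on a smooth irreducible affine variety are integral for the order filtration. A tensor product of two integral vertex algebras is integral.

The next lemma is a form of Kolchin's theorem on intermediate differential fields \cite{Ko}.

\begin{lemma}\label{kolchin}
Let $W$ be integral and let $A\subset\gr W$ be a graded differential subalgebra. There are homogeneous $\varphi_1,\dots,\varphi_m\in A$ such that the fraction field of $A$ is algebraic over $\C(\partial^j\varphi_i)$.
\end{lemma}

\begin{proof}
Let $K$ be the fraction field of $\gr W$. The space $\Omega_{K/\C}$ is a finitely generated module over the left Noetherian skew polynomial ring $K[\partial]$. The $K$-span of $dA$ is a submodule, so it is generated by finitely many $d\varphi_i$. For $\varphi\in A$, the form $d\varphi$ is then a $K$-linear combination of the $d\partial^j\varphi_i$. In characteristic zero this means that $\varphi$ is algebraic over $\C(\partial^j\varphi_i)$.
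\end{proof}

\subsection{Realizations with a $C_2$-cofinite factor}\label{full}
Let $W$ be integral and let $\cC$ be a simple $C_2$-cofinite vertex operator superalgebra of CFT type. A subalgebra $V\subset W\otimes\cC$ has the filtration $F_pV=V\cap(F_pW\otimes\cC)$, and $\gr V$ is a vertex subalgebra of $\gr W\otimes\cC$.

We call $V$ \emph{full} if, for each $\ell$ in some generating set of $\cC$, there is a nonzero $\varphi\in\gr W$ such that $\varphi\otimes\vac$ and $\varphi\otimes\ell$ lie in $\gr V$. For $\cC=\C$ every subalgebra is full.

\begin{lemma}\label{length}
A weak $\cC$-module $N$ generated by one vector $w$ has finite length.
\end{lemma}

\begin{proof}
For vertex operator algebras this follows from \cite{Mi1,Hu}. We recall the argument, which also works for superalgebras.

Choose finitely many homogeneous strong generators $\ell$ and an integer $r$ such that $\ell^r=0$ in $R_\cC$ for each of them. Filter $N$ by the total weight of the fields applied to $w$. In the associated graded module the modes supercommute, $\ell_{(k)}=0$ for large $k$, and $\ell(z)^r=0$. Thus $\ell_{(k)}^r$ is a combination of monomials whose indices have the same sum and a larger sum of squares. So $N$ is spanned by ordered monomials in which each mode occurs fewer than $r$ times.

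It follows that the space $N_d$, obtained by applying operators of degree $d$ to $w$, is finite-dimensional and vanishes for $d\ll0$. It is stable under $L(0)$, and the eigenvalues of $L(0)-d$ on $N_d$ are among those of $L(0)$ on $N_0$. Hence $N$ is a direct sum of finite-dimensional generalized eigenspaces, with weights bounded below. Zhu's algebra is finite-dimensional, so the lowest weights of subquotients of $N$ belong to a finite set. The sum of the dimensions of the corresponding eigenspaces bounds the length of $N$.
\end{proof}

\section{A Noetherian property of vertex operators}

We say that a subspace $S$ of a vertex superalgebra $V$ has \emph{bounded poles} if, for every $a\in V$, we have $a_{(k)}S=0$ for all large $k$.

\begin{theorem}\label{noether}
Let $V$ be a full subalgebra of $W\otimes\cC$, and let $S\subset V$ have bounded poles. Every set of modes of elements of $V$ has a finite subset with the same common kernel in $S$.
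\end{theorem}

Here $V$ is not assumed to be graded or simple. The proof occupies the rest of this section. Put
$$A=\gr V\cap(\gr W\otimes\vac),\qquad \F=\operatorname{Frac}A .$$
By fullness, $\F\otimes_A\gr V$ is a subalgebra of $\operatorname{Frac}(\gr W)\otimes\cC$ containing $\cC$. Since $\cC$ is simple, it has the form $Z\otimes\cC$ for a subspace $Z$. By the definition of $A$ we have $Z=\F$. Thus
\begin{equation}\label{generic}
\F\otimes_A\gr V=\F\otimes\cC .
\end{equation}

\subsection{A filtered module}
Call an even element $a\in F_pV$ \emph{scalar of degree $p$} if its image $\bar a\in\gr_pV$ lies in $A$. For such $a$, for $b\in F_qV$ and for $k\ge0$, we have $a_{(k)}b\in F_{p+q-1}V$. If $b$ is scalar of degree $q$, then $a_{(k)}b$ is scalar of degree $p+q-1$. Both statements follow by writing $a=a_0\otimes\vac+a_1$ with $a_1\in F_{p-1}W\otimes\cC$, and similarly for $b$.

Let $\iota:S\to V$ be the inclusion. Let $M\subset\operatorname{Hom}(S,V)$ be the span of all products of modes composed with $\iota$. By the commutator formula and the assumption on $S$, it is a weak $V$-module.

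For $a\in F_pV$ give the mode $a_{(k)}$ degree $p$. If $a$ is scalar of degree $p$ and $k\ge0$, give it degree $p-1$. Let $M_e$ be spanned by the products of total degree at most $e$. Then
\begin{equation}\label{bound}
M_e(S\cap F_qV)\subset F_{q+e}V .
\end{equation}
This is an analogue of the Kashiwara--Malgrange filtration of a $\mathcal D$-module.

The space $\gr M$ is a weak $\gr V$-module. The nonnegative modes of $\varphi\in A$ act on it as zero. So $\gr M$ is an $A$-module through $\varphi\mapsto\varphi_{(-1)}$, and $\varphi(z)$ acts as $e^{z\partial}\varphi$.

For $a$ scalar of degree $p$ and $k\ge0$, the mode $a_{(k)}$ induces an operator $\delta_k(a)$ of degree $p-1$ on $\gr M$. The commutator formula gives
\begin{equation}\label{comm}
\begin{aligned}
{}[\delta_k(a),\bar b_{(l)}]&=\sum_{j=0}^k\binom kj\,\overline{(a_{(j)}b)}_{(k+l-j)},\\
[\delta_k(a),\delta_l(b)]&=\sum_{j=0}^k\binom kj\,\delta_{k+l-j}(a_{(j)}b),
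\end{aligned}
\end{equation}
where in the second line $b$ is scalar and $l\ge0$. For scalar $a$ and $b$ we also have
\begin{equation}\label{leibniz}
\delta_k(a_{(-1)}b)=\sum_{j\ge0}\frac1{j!}\Bigl((\partial^j\bar a)\,\delta_{k+j}(b)+(\partial^j\bar b)\,\delta_{k+j}(a)\Bigr).
\end{equation}
Indeed, the other terms of the normally ordered product contain two nonnegative modes, so they have lower degree.

By (\ref{comm}), the commutator with $\delta_k(a)$ is a derivation of $A$. Hence the operators $\delta_k(a)$ extend to
$$\overline M=\F\otimes_A\gr M,$$
and (\ref{comm}) and (\ref{leibniz}) remain true there. By (\ref{generic}), $\overline M$ is also a weak $\F\otimes\cC$-module. It is generated by the class $\bar\iota$ under $\F$, the modes of $\cC$ and the $\delta_k(a)$.

\subsection{The ascending chain condition}

\begin{proposition}\label{acc}
The $\F\otimes\cC$-submodules of $\overline M$ that are stable under all $\delta_k(a)$ satisfy the ascending chain condition.
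\end{proposition}

\begin{proof}
Let $\overline M^{(r)}$ be the $\F\otimes\cC$-submodule generated by the products of at most $r$ operators $\delta_k(a)$ applied to $\bar\iota$. This filtration is exhaustive and starts at $r=0$. Let $G$ be the associated graded module.

By (\ref{comm}), the operators $\delta_k(a)$ on $G$ commute with each other and with $\F\otimes\cC$. So each of them is determined by its value on $\bar\iota$. In particular, for fixed $a$ they vanish on $G$ when $k$ is large. Changing $a$ by an element of $F_{p-1}V$ changes $\delta_k(a)$ by a mode of $\gr V$. Hence on $G$ the operator $\delta_k(a)$ depends only on $\bar a$.

We claim that the $\F$-span $\Theta\subset\operatorname{End}G$ of these operators is finite-dimensional. Choose $\varphi_1,\dots,\varphi_m\in A$ as in Lemma \ref{kolchin}. The span $\Theta_0$ of the $\delta_k(\varphi_i)$ is finite-dimensional. Put $T=\Theta/\Theta_0$ and define
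$$D:A\to T((z))/T[[z]],\qquad D(\varphi)=\sum_{k\ge0}\delta_k(\varphi)z^{-k-1}.$$
The target is an $\F[[z]]$-module. We regard it as an $\F$-vector space through the homomorphism $e^{z\partial}:\F\to\F[[z]]$. Then (\ref{leibniz}) says that $D$ is a derivation, so it extends to $\F$.

We have $D(\varphi_i)=0$ and $D(\partial\varphi)=\partial_zD(\varphi)$. Therefore $D$ vanishes on $\C(\partial^j\varphi_i)$, and hence on its algebraic extension $\F$. Thus $\Theta=\Theta_0$.

Let $N$ be the weak $\cC$-module generated by $\bar\iota$, and let $P=\operatorname{Sym}_\F\Theta$, a Noetherian ring. Then $G$ is a quotient of $P\otimes_\C N$. By Lemma \ref{length}, $N$ has finitely many composition factors $N_i$. Each has countable dimension, so its endomorphisms are scalars. Hence the submodules of $P\otimes N_i$ have the form $I\otimes N_i$ with $I$ an ideal of $P$. So $G$ is Noetherian, and therefore so is $\overline M$.
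\end{proof}

\subsection{Proof of Theorem \ref{noether}}
Let $M'\subset M$ be the submodule generated by the given modes composed with $\iota$, with the induced filtration. It is the directed union of the submodules generated by finitely many of them. By Proposition \ref{acc}, one of these, say $M''$, satisfies
\begin{equation}\label{same}
\F\otimes_A\gr M''=\F\otimes_A\gr M'.
\end{equation}
Let $v\in S$ be killed by $M''$. We must show that it is killed by $M'$.

Suppose not. Write $\deg$ for the filtration degree of a nonzero vector of $V$. Consider the integers $\deg m(v)-e$, where $m\in M'\cap M_e$ and $m(v)\ne0$. By (\ref{bound}) they are at most $\deg v$. Choose $m$ and $e$ for which the maximum is attained.

By (\ref{same}), there are a scalar element $a$ of some degree $p$, with $\bar a\ne0$, and an element $m''\in M''$ such that
$$m_1=a_{(-1)}m-m''\in M'\cap M_{e+p-1}.$$
Now $m_1(v)=a_{(-1)}m(v)$. Since $\gr W$ is a domain, this vector is nonzero and has degree exactly $p+\deg m(v)$. Thus
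$$\deg m_1(v)-(e+p-1)=\deg m(v)-e+1,$$
which contradicts maximality. \qed

\section{Strong generators, cosets and unitary subalgebras}

\begin{proof}[Proof of Theorem \ref{A}]
Part (1) is the case $\cC=\C$ of part (2). By Lemma \ref{dual}(1), the space $S_V$ has bounded poles. Apply Theorem \ref{noether} to the modes $\tau(a)$, and then use Lemma \ref{dual}(3).
\end{proof}

\begin{corollary}\label{cosets}
Let $W$ be integral and self-dual, and consider subalgebras stable under $L(0)$ and $L(1)$.
\begin{itemize}
\item[(1)] Every such subalgebra on which the form is nondegenerate is strongly finitely generated. These nondegenerate subalgebras satisfy the ascending chain condition.
\item[(2)] Let $U$ be one of them, and suppose that $W$ is a direct sum of graded irreducible $U$-modules. Then $\operatorname{Com}(U,W)$ is strongly finitely generated.
\end{itemize}
\end{corollary}

\begin{proof}
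The first assertion of (1) is Theorem \ref{A}. The second follows by applying it to the union of a chain.

For (2), put $U'=\operatorname{Com}(U,W)$. The isotypic component of the vacuum $U$-module is $U\otimes U'$. As $U$ is its own contragredient, this component is orthogonal to the others, so the form is nondegenerate on it. There the form is the tensor product of the forms on $U$ and $U'$. Hence it is nondegenerate on $U'$.
\end{proof}

Part (1) covers every unitary subalgebra of a Heisenberg vertex algebra, in particular the subalgebra generated by any set of real quasi-primary vectors.

In part (2) we may take for $U$ the affine vertex algebra of a simple Lie algebra at any irrational level, since its ordinary modules are completely reducible. For the cosets considered in \cite{CL}, finite generation was obtained outside a countable set of levels.

\begin{remark}
Self-duality cannot be omitted, even for subalgebras containing the conformal vector. The Weyl vertex algebra of rank two is graded by charges in $\Z^2$. The sum of the components with charge in $\{(0,0)\}\cup\{(i,j):i>0\}$ is a conformal subalgebra. It is not finitely generated, because this monoid is not.
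\end{remark}

\section{Graded subalgebras of lattice vertex superalgebras}

Let $\h$ be a finite-dimensional vector space with a nondegenerate symmetric form. Let $L\subset\h$ be a finitely generated subgroup on which the form is integral. We write $V_L=\bigoplus_{\alpha\in L}M_\h(1)e^\alpha$. Its conformal vector is the standard one plus $\partial\rho$ for some $\rho\in\h$.

In general $V_L$ is not integral, since $e^\alpha_{(-1)}e^\alpha=0$ when $\langle\alpha,\alpha\rangle>0$. We correct this with a lattice of opposite signature. The same device turns symplectic fermions into the Weyl vertex algebra in \cite{AM}.

\subsection{The half-lattice vertex algebra}
Let $V_L^-$ be the lattice vertex superalgebra for the opposite form, with Heisenberg fields $h^-$ for $h\in\h$. Put
$$\Pi=\bigoplus_{\alpha\in L}M_\h(1)e^\alpha\otimes M^-_\h(1)e^\alpha\subset V_L\otimes V_L^- .$$
This is a purely even vertex algebra attached to an isotropic lattice (cf. \cite{BDT}). Its cocycle is symmetric, so we can rescale the vectors $x^\alpha=e^\alpha\otimes e^\alpha$ to have $x^\alpha_{(-1)}x^\beta=x^{\alpha+\beta}$.

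The $x^\alpha$ and the fields $c_h=h+h^-$ generate a commutative subalgebra, and
\begin{equation}\label{half}
\partial x^\alpha=c_\alpha x^\alpha,\qquad [h^-_{(m)},x^\alpha(z)]=-\langle h,\alpha\rangle z^mx^\alpha(z).
\end{equation}
As a vector space, $\Pi$ is the tensor product of $\C[L]$ with the polynomial ring in the negative modes of the $c_h$ and the $h^-$. Filter it by the degree in the modes of the $h^-$. Then $\gr\Pi=\C[L]\otimes\C[\partial^jc_h,\partial^jh^-]$, so $\Pi$ is integral.

\begin{lemma}\label{pole}
If $a\in M_\h(1)e^\alpha$ and $v\in M_\h(1)e^\beta$ are nonzero, then $a(z)v\notin z^{\langle\alpha,\beta\rangle+1}V_L[[z]]$.
\end{lemma}

\begin{proof}
In $\Pi$ we have, up to a nonzero constant,
\begin{equation}\label{twist}
(a\otimes e^\alpha)(z)(v\otimes e^\beta)=a(z)v\otimes z^{-\langle\alpha,\beta\rangle}\bigl(e^{\alpha+\beta}+O(z)\bigr).
\end{equation}
The constant term of the left side is nonzero, because $\gr\Pi$ is a domain.
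\end{proof}

\subsection{Proof of Theorem \ref{B}}
Let $V=\bigoplus_\alpha V^\alpha$ be a self-dual graded subalgebra, and let $\h_V$ be the span of the $\alpha$ with $V^\alpha\ne0$. The form pairs $V^\alpha$ with $V^{-\alpha}$. So this set of $\alpha$ is symmetric, and $S_V=\bigoplus_\beta S^\beta$ is $L$-graded.

Let $0\ne a\in V^\alpha\cap V_n$. If $S^\beta\ne0$, then Lemmas \ref{dual}(1) and \ref{pole} give $\langle\alpha,\beta\rangle\ge-2n$. Apply this to $\pm\alpha$, with $\alpha$ running over a basis of $\h_V$ chosen from the set above. We obtain:
\begin{equation}\label{finite}
\text{the linear forms $\langle\,\cdot\,,\beta\rangle|_{\h_V}$ with $S^\beta\ne0$ form a finite set.}
\end{equation}

Now consider the subalgebra
$$\widetilde V=\bigoplus_\alpha V^\alpha\otimes M^-_\h(1)e^\alpha\subset\Pi .$$
Fix a linear form $\lambda$ in the set (\ref{finite}). Let $\widetilde S_\lambda$ be the sum of the spaces $S^\beta\otimes e^\beta$ over all $\beta$ that induce $\lambda$.

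If $f\in M^-_\h(1)e^\alpha$ has Heisenberg weight $m$, then $f(z)e^\beta$ has a pole of order at most $m+\langle\alpha,\beta\rangle$. Hence $\widetilde S_\lambda$ has bounded poles in $\widetilde V$.

By (\ref{twist}), for $a\in V^\alpha\cap V_n$ the mode $(a\otimes e^\alpha)_{(2n+\lambda(\alpha)-1)}$ sends $v\otimes e^\beta\in\widetilde S_\lambda$ to a nonzero multiple of $\tau(a)v\otimes e^{\alpha+\beta}$. Apply Theorem \ref{noether} to these modes, once for each $\lambda$. We get finitely many $L$-homogeneous elements $a$ for which the $\tau(a)$ have the same common kernel in $S_V$ as all of them. Lemma \ref{dual}(3) finishes the proof. \qed

\section{$C_2$-cofiniteness and screening operators}

In this section $V$ is a self-dual graded subalgebra of $V_L$ containing $e^{\alpha_1},\dots,e^{\alpha_r}$, where $\alpha_1,\dots,\alpha_r$ is a basis of $\h$. We will recover the Heisenberg fields by inverting these exponentials. Inverting a field in this way is familiar from inverse Hamiltonian reduction \cite{Ad}; see also \cite{ADS} for localization of modules.

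\subsection{Localization}
Put $x_i=x^{\alpha_i}$ and $\Delta=x^{\alpha_1+\dots+\alpha_r}$. Let $\Pi_+\subset\widetilde V$ be the subalgebra generated by the $x_i$ and the $h^-$. Let $\Pi_0\subset\Pi$ be the subalgebra generated by the $x_i^{\pm1}$ and the $h^-$. By (\ref{half}), $\Pi_0$ contains all $c_h$, and hence it contains $M_\h(1)$.

The commuting operators $\Delta_{(j)}$, $j\ge-1$, act locally nilpotently on $\Pi_0/\Pi_+$. For $j\ge0$ this holds because they lower the filtration. For $j=-1$ it follows by induction on the filtration degree, since $\gr\Pi_0=(\gr\Pi_+)[\Delta^{-1}]$.

For $b\in F_p\Pi$ and all $k,l$ we have $(\operatorname{ad}\Delta_{(k)})^{p+1}b_{(l)}=0$. Consequently, in a weak $\widetilde V$-module the vectors killed by a power of $\Delta_{(k)}$ form a submodule.

\begin{proposition}\label{local}
Let $E_0$ be a weak $\widetilde V$-module on which $\Delta_{(j)}$ is locally nilpotent for all $j>k$, and put $\theta=\Delta_{(k)}$. Then $E=E_0[\theta^{-1}]$ is a weak $\widetilde V$-module. It is also a weak $\Pi_0$-module, and the two actions agree on $\widetilde V\cap\Pi_0$.
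\end{proposition}

\begin{proof}
The modes of $b\in F_p\widetilde V$ are differential operators of order at most $p$ on the $\C[\theta]$-module $E_0$. So they extend uniquely to differential operators on $E$. The vector $b_{(l)}\theta^{-m}e$ is a $\C[\theta^{\pm1}]$-linear combination of the $b_{(l)}\theta^ie$ with $0\le i\le p$, so it vanishes for large $l$. Each instance of the Jacobi identity says that a differential operator of finite order vanishes, so it remains true on $E$.

Let $B$ be the commutative algebra generated by $\theta^{-1}$ and the modes of the vertex algebra generated by the $x_i$. For $e\in E$ put $B_e=B/\operatorname{Ann}(e)$. The Laurent series $\Delta(z)=\prod_ix_i(z)\in B_e((z))$ has an invertible coefficient, and all earlier coefficients are nilpotent. Hence it is invertible, and so is each $x_i(z)$.

This defines mutually commuting fields $x_i(z)^{\pm1}$ on $E$. Since $\operatorname{ad}h^-_{(m)}$ is a derivation of $B$, the commutation relation in (\ref{half}) also holds for $x_i(z)^{-1}$. Together with the Heisenberg relations, these are defining relations of $\Pi_0$. So $E$ is a weak $\Pi_0$-module.

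For $u\in\widetilde V\cap\Pi_0$, let $\mathcal Y(u,z)$ be the difference of the two fields attached to $u$. It vanishes on $\Pi_+$, and it satisfies the commutator and iterate formulas with elements of $\Pi_+$. Suppose that $\mathcal Y\ne0$. By local nilpotency on $\Pi_0/\Pi_+$, there is $u$ such that $\mathcal Y(u,z)\ne0$ and $\mathcal Y(\Delta_{(j)}u,z)=0$ for all $j\ge-1$.

The cases $j\ge0$ say that $\mathcal Y(u,z)$ commutes with all modes of $\Delta$. Thus $\Delta(z)$ acts as an invertible Laurent series on the coefficients of $\mathcal Y(u,z)e$. The case $j=-1$ says that $\Delta(z)\mathcal Y(u,z)e=0$. Therefore $\mathcal Y(u,z)=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
By Theorem \ref{B}, the algebra $R_V$ is finitely generated. It suffices to show that its homogeneous elements of positive weight are nilpotent. Since $\h_V=\h$, statement (\ref{finite}) shows that $R_V$ has only finitely many nonzero $L$-graded components. So elements of nonzero $L$-degree are nilpotent.

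Now let $g\in V^0\subset M_\h(1)$ have weight $n>0$. Suppose that $g$ is not nilpotent in $R_V$. By Lemma \ref{dual}(2), $\tau(g)$ is not nilpotent on $S^0$.

The map $\iota:S^0\to\widetilde V$, $v\mapsto v\otimes\vac$, generates a weak $\widetilde V$-submodule of $\operatorname{Hom}(S^0,\widetilde V)$. The vectors $\iota_s=\tau(g)^s\iota$ are all nonzero. Let $k_s$ be the largest integer such that no power of $\Delta_{(k_s)}$ kills $\iota_s$. It exists and is at least $-1$, because $\Delta_{(-1)}$ is injective on $\Pi$. The sequence $k_s$ is nonincreasing, so it has a constant value $k$ for $s\ge s_0$.

Apply Proposition \ref{local} to the module $E_0$ generated by $w=\iota_{s_0}$. By the choice of $k$,
\begin{equation}\label{nonzero}
\tau(g)^sw\ne0\quad\text{in }E\quad\text{for all }s\ge0 .
\end{equation}

Consider the action of $h=c_h-h^-\in\Pi_0$ on $E$. We have $h^-_{(m)}w=0$ for $m>0$. Moreover,
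$$c_{\alpha_i}(z)=x_i(z)^{-1}\partial_zx_i(z)\quad\text{in }B_w((z)).$$
Over a field, a logarithmic derivative has at most a simple pole. So the coefficients of $z^{-m-1}$ with $m>0$ lie in every prime ideal of $B_w$. They are therefore nilpotent, and only finitely many are nonzero.

The positive modes of the $c_h$ and the $h^-$ all commute. Hence $w$ is killed by every monomial in the $h_{(m)}$, $m>0$, whose indices have a large enough sum.

By Proposition \ref{local}, $g$ acts on $E$ as an element of $M_\h(1)$. So $\tau(g)^s$ is a sum of normally ordered monomials in the $h_{(m)}$ whose indices add up to $sn$. It kills $w$ for large $s$, contrary to (\ref{nonzero}). \qed

\subsection{Kernels of screening operators}

\begin{corollary}\label{screening}
Let $L$ be a positive definite integral lattice and $\h=\C\otimes L$. Let $\beta_1,\dots,\beta_m$ be vectors of the dual lattice which lie in an open half-space, and suppose that each $e^{\beta_i}$ has conformal weight one. If
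$$V=\bigcap_{i=1}^m\operatorname{Ker}_{V_L}e^{\beta_i}_{(0)}$$
is simple, of CFT type, and $L(1)V_1=0$, then $V$ is $C_2$-cofinite.
\end{corollary}

\begin{proof}
The kernel is an $L$-graded subalgebra containing the conformal vector. It contains $e^\alpha$ whenever $\langle\alpha,\beta_i\rangle\ge0$ for all $i$. These inequalities define a cone with nonempty interior, whose lattice points span $\h$. So Theorem \ref{C} applies.
\end{proof}

\begin{remark}
In rank one, the corollary derives the $C_2$-cofiniteness of the triplet algebra \cite{AM2} from its simplicity. Theorem \ref{C} also recovers the $C_2$-cofiniteness of the vacuum space $\Omega(\mathcal U^{(3)})$, which is obtained in \cite{AM} from Miyamoto's theorem. Indeed, that algebra is the $\Z_3$-orbifold of three pairs of symplectic fermions, a graded subalgebra of $V_{\Z^3}$ containing $e^{3\alpha_i}$ for the standard basis $\alpha_i$.
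\end{remark}

Our proofs use a domain of leading terms, which a general subalgebra of a $C_2$-cofinite vertex algebra does not provide. The theorems above and the orbifold theorem of \cite{Ri} suggest the following statement, which we have not proved.

\begin{conjecture}
Every self-dual subalgebra of a strongly finitely generated vertex operator superalgebra is strongly finitely generated.
\end{conjecture}

\end{document}
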